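\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\bG}{\mathbf G}
\newcommand{\bg}{\mathbf g}
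\newcommand{\bb}{\mathbf b}
\newcommand{\bk}{\mathbf k}
\newcommand{\sM}{\mathsf M}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{\underline}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Newt}{\operatorname{Newt}}
\newcommand{\len}{\operatorname{len}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Spectral curves and stability conditions]{Spectral curves, tropical limits\\ and stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the periods of smooth $SL_n$ spectral curves are the central charges of Bridgeland stability conditions, for every $n\geq 3$ and every hyperbolic Riemann surface with at least two punctures. The category is the $3$-Calabi-Yau category of the Fock-Goncharov quiver with any nondegenerate potential. The stability conditions form a holomorphic family over the universal cover of the whole complement of the discriminant in the Hitchin base. This extends a construction of Bridgeland and Smith to higher rank. The heart is read off from the $R\to\infty$ tropical limit of a family of flat connections, without using spectral networks.
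\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The irregular connections of Bridgeland-Toledano Laredo \cite{BT} and of Gaiotto-Moore-Neitzke \cite{GMN1}, which Filippini, Garcia-Fernandez and Stoppa compare in \cite{FGS}, are built from a family of BPS spectra obeying the wall-crossing formula \cite{KS1}. In the main examples the parameter space is the base of a Hitchin system, the central charge is a period
\begin{equation}\label{period}
Z_b(\gamma)=\oint_\gamma\lambda
\end{equation}
of the spectral curve, and the spectrum is supposed to count stable objects in a $3$-Calabi-Yau category. For this to make sense the periods must be the central charges of stability conditions. For $SL_2$ this was proved by Bridgeland and Smith \cite{BS}, and by Haiden \cite{Ha} for closed surfaces. In this paper we prove it for $SL_n$ on punctured surfaces.

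Fix $n\geq3$ and a surface of genus $\mathsf g$ with $p\geq2$ punctures, where $\mathsf g+p\geq3$. Let $\cB$ be the space of tuples $b=(C,D,q_2,\dots,q_n)$, with $(C,D)$ in the Teichm\"uller space of this surface and $q_k\in H^0(K_C(D)^{k})$, such that the spectral curve
\[
\lambda^n+q_2\lambda^{n-2}+\dots+q_n=0
\]
in the total space of $K_C(D)$ is smooth and unramified over $D$. Let $\pi\colon\Sigma_b\to C\setminus D$ be its restriction to the punctured surface. The \emph{charge lattice} is
\[
\Gamma_b=\ker\big(\pi_*\colon H_1(\Sigma_b,\Z)\to H_1(C\setminus D,\Z)\big),
\]
with its intersection form. On the other side, choose an ideal triangulation without self-folded triangles and let $Q$ be the quiver of its $n$-triangulation \cite{FG}. A potential $W$ on $Q$ defines a $3$-Calabi-Yau category $\cD(Q,W)$, the derived category of finite-dimensional modules over the complete Ginzburg algebra.\\

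\noindent\textbf{Existence of stability conditions.} Our main result is the following.

\begin{theorem}\label{main}
Let $W$ be any nondegenerate potential on $Q$. Over the universal cover $\widetilde\cB$ there are an isomorphism $\Gamma\cong K_0(\cD(Q,W))$, taking the intersection form to the Euler form, and a holomorphic map
\[
\widetilde\cB\to\Stab(\cD(Q,W)),\qquad b\mapsto\sigma_b,
\]
such that $\sigma_b$ has central charge \eqref{period}. Every $\sigma_b$ has the support property.
\end{theorem}

The sign of the intersection form is fixed in Section \ref{setup}. Fixing $(C,D)$ and the residues of $\lambda$, we obtain stability conditions over the smooth locus of the Coulomb branch of the corresponding theory of class $\mathcal S$.

A statement of this kind is part of the conjectural pictures of Kontsevich and Soibelman \cite{KS2} and of Goncharov \cite[Section 6]{Go}. Smith \cite{Sm} embedded $\cD(Q,W)$, for certain potentials over the Novikov field, in the Fukaya category of a threefold attached to $b$. Haiden, Katzarkov and Simpson \cite{HKS} state a parallel conjecture for Fukaya categories with coefficients and verify it in examples. Families of polynomial cubic differentials are treated in \cite{Wu}, and the finite webs of one cubic differential on the three-punctured sphere in \cite{KT}. The difficulty in higher rank is that the method of \cite{BS} starts from a finite heart determined by the horizontal foliation. For $n\geq3$ the foliation is replaced by a spectral network \cite{GMN2}, which can be dense, and the spectrum can grow exponentially \cite{GLMMN}. No finite heart is available in general.\\

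\noindent\textbf{Tropical limit.} Our main idea is to find the heart in the $R\to\infty$ limit of flat connections. The analogous limit is used in \cite{FGS} to pass from stability data to tropical geometry, and we go in the opposite direction. Let $\nabla_R=\nabla_0-iR\varphi$, where the Higgs field $\varphi$ has spectral curve $\Sigma_b$. Call $b$ \emph{generic} if $\Im Z_b$ is injective on $\Gamma_b$ and the residues of $\lambda$ over each puncture have distinct imaginary parts.

\begin{theorem}\label{tropical}
For generic $b$ the Fock-Goncharov coordinates $y_j$ of $\nabla_R$ satisfy
\[
\log|y_j|=-R\Im Z_b(\gamma_j)+O(1)
\]
for a basis $(\gamma_j)$ of $\Gamma_b$. Up to mutations and an autoequivalence, $\sigma_b$ is the unique stability condition in which the simple modules have central charges $Z_b(\gamma_j)$ and all modules have Harder-Narasimhan phases in $(-1,1)$.
\end{theorem}

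Thus the heart of $\sigma_b$ is the tilt of a module category at the torsion pair defined by a tropical point. It need not have finite length.\\

\noindent\textbf{Regular functions and the support property.} We have to show that $\Re Z_b$ is uniformly positive on all modules which are semistable near this tropical point. We never describe these modules. Instead we prove two facts:
\begin{enumerate}
\item the leading exponent of any element of the upper cluster algebra is nonnegative on semistable modules (Corollary \ref{nonneg});
\item there are spin network functions whose leading exponents span a cone with $\Re Z_b$ in its interior (Theorem \ref{cycles} and Proposition \ref{networks}).
\end{enumerate}
The first holds for every quiver with a reddening sequence.

We do not identify the stable objects with finite webs, nor their Donaldson-Thomas invariants with the counts of \cite{GMN2}. Once-punctured surfaces are excluded because we use the results of \cite{GS}.\\

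\noindent\textbf{Plan of the paper.} Section \ref{sec:cat} relates stability conditions to the cluster category and gives an existence criterion. Section \ref{sec:upper} proves fact (1). Section \ref{sec:loc} collects what we need on decorated local systems. Section \ref{sec:limit} studies the $R\to\infty$ limit and proves fact (2). Theorems \ref{main} and \ref{tropical} are proved in Section \ref{sec:proof}.

\section{Stability conditions and the cluster category}\label{sec:cat}

In this Section and the next, $Q$ is any finite connected quiver without loops or $2$-cycles which has a reddening sequence. We write $I$ for its set of vertices and fix a nondegenerate potential $W$ over $\C$.

\subsection{The categories}
We recall some facts from \cite{Am,KY}. Let $\bG=\bigoplus_{i\in I}P_i$ be the complete Ginzburg algebra and $\per$ its perfect derived category. The reddening sequence implies that the Jacobian algebra $H^0(\bG)$ is finite-dimensional. Then $\per$ is Hom-finite and contains $\cD=\cD(Q,W)$. It has a standard $t$-structure, whose heart $\cH$ is the category of finite-dimensional $H^0(\bG)$-modules, and the truncations $\tau_{>-m}Y$ of a perfect object lie in $\cD$. We have
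\begin{equation}\label{CY}
\Hom(E,Y)\cong\Hom(Y,E[3])^*\qquad(E\in\cD,\ Y\in\per).
\end{equation}
The cluster category $\cC=\per/\cD$ is $2$-Calabi-Yau, and the image $T=\bigoplus T_i$ of $\bG$ is a cluster-tilting object. A \emph{two-term object} is a complex $P^0\to P^1$ of sums of the $P_i$, placed in degrees $0$ and $1$. Every object of $\cC$ is the image of a two-term object, and two-term objects satisfy
\begin{equation}\label{half}
\dim\Ext^1_\cC(Y,Y')=\dim\Ext^1(Y,Y')+\dim\Ext^1(Y',Y).
\end{equation}

Put $N=K_0(\cD)=\Z^I$, with the basis $(e_i)$ of simple modules. We write $\ul E\in N$ for the class of $E\in\cD$, and $[Y]=\chi(Y,-)\in N^\vee$ for $Y\in\per$. Stability conditions $(Z,\cP)$ are always assumed to have the support property. By \cite{Br,Ba} the map to the central charge is a local homeomorphism, and a path of central charges can be lifted as long as the constant in the support property stays bounded.

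\subsection{Lifts}
Let $A$ be the heart of a bounded $t$-structure $(\cD_A^{\leq0},\cD_A^{\geq0})$ on $\cD$. Put
\[
\cL(A)=\{K\in\per:\ \Hom(K,E[i])=0\text{ for }E\in A,\ i\neq0,1\}.
\]
The next lemma is a version of Amiot's fundamental domain theorem; compare \cite{IY}.

\begin{lem}\label{lifts}
\begin{enumerate}[(i)]
\item The $t$-structure extends to $\per$, with aisle $\per_A^{\leq0}={}^\perp\cD_A^{\geq1}$. If $K\in\cL(A)$ then $\Hom(K,\per_A^{\leq-2})=0$. Hence $\Ext^1(K,-)$ takes a morphism in $\per_A^{\leq0}$ which is onto on $H^0_A$ to a surjection.
\item For $K,K'\in\cL(A)$ the map $\Hom(K,K'[i])\to\Hom_\cC(K,K'[i])$ is bijective for $i\leq0$ and injective for $i=1$.
\item Every $X\in\cC$ is the image of an object of $\cL(A)$, unique up to isomorphism, called its \emph{lift}. If $Y$ represents $X$ and $\Hom(Y,\cD_A^{\leq-2})=0$, the lift is $\tau^A_{\leq0}Y$.
\end{enumerate}
\end{lem}

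\begin{proof}
(i) As $\cH$ has finitely many simple objects, the two $t$-structures on $\cD$ are at bounded distance. So $\tau_{\leq-m}Y\in\per_A^{\leq0}$ for $m\gg0$, and it remains to truncate $\tau_{>-m}Y\in\cD$. The same decomposition gives the vanishing, since a perfect object has no morphisms to objects concentrated in very negative degrees. The last claim holds because the cocone of such a morphism lies in $\per_A^{\leq0}$.

(ii) Let $Y$ satisfy $\Hom(Y,\cD_A^{\leq-2})=0$, that is $\Hom(\cD_A^{\leq0},Y[1])=0$ by \eqref{CY}. The space $\Hom_\cC(K,Y)$ is the colimit of $\Hom(K,Y')$ over triangles $Y\to Y'\to E\to Y[1]$ with $E\in\cD$. The last map factors through $\tau^A_{\geq1}E$, so triangles with $E\in\cD_A^{\geq1}$ are cofinal. For these $\Hom(K,Y')=\Hom(K,Y)$. For $Y[1]$ we can take $E\in\cD_A^{\geq0}$, which gives injectivity.

(iii) A representative $Y$ as stated is $Y_0[-m]$, where $Y_0$ is a two-term object representing $X[m]$ and $m\gg0$. Its truncation is an extension of $Y$ by an object of $\cD_A^{\geq2}$, and the latter has no morphisms to $\cD_A^{\leq-2}$ by \eqref{CY}. Uniqueness follows from (ii).
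\end{proof}

\begin{lem}\label{auto}
There is a fully faithful exact functor $\Phi\colon\per\to\per$ which restricts to an autoequivalence of $\cD$, takes $P_i$ to the lift of $T_i$, and satisfies $\Phi(Y)\cong Y$ in $\cC$ for all $Y$.
\end{lem}

\begin{proof}
Let $P$ be the lift of $T$. By Lemma \ref{lifts} and the rigidity of $T$, the dg algebra $\operatorname{REnd}(P)$ is the truncation in degrees $\leq0$ of the endomorphism algebra of $T$ in the dg quotient $\per/\cD$. The same holds for $\bG$, which is the lift for $A=\cH$. So these dg algebras are quasi-isomorphic, compatibly with their maps to $\operatorname{End}_\cC(T)$. This gives a fully faithful $\Phi$ with $\Phi(\bG)=P$, and $\Phi(Y)\cong Y$ in $\cC$ for two-term $Y$.

Let $E\in\cD$. For $m\gg0$ the proof of Lemma \ref{lifts}(ii) gives $\Hom_\cC(T,\Phi(E)[-m])=H^{-m}(E)=0$. As $T$ is cluster-tilting, $\Phi(E)=0$ in $\cC$. So $\Phi(\cD)\subset\cD$, and $\Phi(Y)\cong Y$ in $\cC$ for all $Y$. The cone of the counit $\Phi(\operatorname{RHom}(P,E))\to E$ lies in $\cD$ and is right orthogonal to $\Phi(\cD)$, hence also left orthogonal by \eqref{CY}. Thus $\Phi(\cD)$ is a nonzero direct factor of $\cD$. Since $Q$ is connected it is all of $\cD$.
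\end{proof}

\subsection{Tilted hearts}
Let $h\in N^\vee_\R$. A module $E$ is \emph{$h$-semistable} if $h(E)=0$ and $h\leq0$ on its submodules. Let $\cT_h$ consist of the modules with $h>0$ on all nonzero quotients, and $\cF_h$ of those with $h\leq0$ on all submodules. This is a torsion pair in $\cH$, with tilted heart $A_h=\langle\cF_h,\cT_h[-1]\rangle$. For a two-term object $Y$ let $U_h(Y)$ be the torsion-free quotient of $H^1(Y)$. It is the largest quotient of $H^1(Y)$ on which $h$ is minimal.

\begin{lem}\label{tilt}
Let $U=U_h(Y)$. The lift of $Y$ for $A_h$ is the cocone $K$ of $Y\to U[-1]$. Moreover $[K]=[Y]+[U]$, and $\Ext^1(K,E)\cong\Hom(E,U)^*$ for $E\in\cF_h$.
\end{lem}

\begin{proof}
We have $H^{\geq2}(K)=0$ and $H^1(K)\in\cT_h$, so $K$ lies in the aisle. If $E\in\cD_{A_h}^{\leq-2}$ then $\Hom(Y,E)=0$ and $\Hom(U[-2],E)=\Hom(H^{-1}(E),U)^*=0$. So $K\in\cL(A_h)$. For $E\in\cF_h$ we get $\Ext^1(K,E)=\Hom(U,E[3])=\Hom(E,U)^*$.
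\end{proof}

Call a stability condition \emph{adapted} if $\cH\subset\cP(-1,1)$. This is an open condition. It implies $\cP(-1,0]=A_{\Im Z}$, so an adapted stability condition is determined by $Z$.

For any $\sigma$ let $\ind_\sigma(X)\in N^\vee$ be the class of the lift of $X$ for the heart $\cP(-1,0]$. Let $\Phi$ be given by Lemma \ref{auto} for this heart, so that $\Phi(\cH)\subset\cP(-1,1]$. If $\Im Z$ is injective then $\Phi^{-1}\sigma$ is adapted, and for $X$ represented by a two-term object $Y$ we have
\begin{equation}\label{index}
\ind_\sigma(X)=\Phi\big([Y]+[U_h(Y)]\big),\qquad h=\Im Z\circ\Phi.
\end{equation}
Here $\Phi$ acts on $N$ and $N^\vee$ preserving the pairing, and $\Phi[P_i]=\ind_\sigma(T_i)$.

\subsection{An existence criterion}

\begin{definition}
A pair $(h,v)$ of elements of $N^\vee_\R$ is \emph{positive} if there are $c>0$ and a neighbourhood of $h$ such that $v(E)\geq c\dim E$ whenever $E$ is $h'$-semistable for some $h'$ in this neighbourhood.
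\end{definition}

\begin{proposition}\label{criterion}
If $(h,v)$ is positive, there is an adapted stability condition with central charge $v+ih$. It depends continuously on $(h,v)$.
\end{proposition}

\begin{proof}
Let $w$ be close to $v$. Along a segment $h'+sw$ in the given neighbourhood the torsion classes increase with $s$. Indeed, at the first time that a module left the torsion class it would have a nonzero semistable quotient with $w<0$. So there are $\eps,\eta>0$ such that
\[
\cT_{h-\eps v}\subset\cT_{h-\eta\dim}\subset\cT_h\subset\cT_{h+\eta\dim}\subset\cT_{h+\eps v}.
\]
Hence $h\geq\eta\dim$ on $\cT_{h-\eps v}$ and $h\leq-\eta\dim$ on $\cF_{h+\eps v}$. A module in $\cT_{h+\eps v}\cap\cF_{h-\eps v}$ is filtered by its torsion submodules for the weights $h+sv$, with semistable factors. So $v\geq c\dim$ on such modules.

Suppose that an adapted stability condition with $Z=v+ih$ exists, and let $E\in A_h[1]$ be semistable. Let $E'\subset H^{-1}(E)$ be the torsion part for $h+\eps v$, and let $E''$ be the torsion-free quotient of $H^0(E)$ for $h-\eps v$. Then $E'[1]$ is a subobject of $E$ with $\Re Z\leq-c\dim E'$, and $E''$ is a quotient with $\Re Z\geq c\dim E''$. By semistability one of them is zero. If $m$ is the total dimension of the other two pieces of the cohomology of $E$, then
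\[
\Im Z(E)\geq\eta m,\qquad|\Re Z(E)|\geq c(\dim E'+\dim E'')-\|v\|m.
\]
This bounds the support constant in terms of $c$, $\eta$ and $\|v\|$.

Now put $v_s=(1-s)\dim+sv$ for $s\in[0,1]$. The pairs $(h,v_s)$ are positive with uniform constants. For $s=0$ there is a stability condition with $\cH\subset\cP(-\frac12,\frac12)$. The set of $s$ for which an adapted stability condition exists is open, and by the uniform bound there is a limit at its first boundary point. Suppose that the limit is not adapted. Then a simple module receives a nonzero map from a stable object of phase $1$, or has one to a stable object of phase $-1$. This object stays stable for nearby $s$, with the same phase because $\Im Z$ is fixed, a contradiction. So we reach $s=1$. Continuity follows from openness and uniqueness.
\end{proof}

\subsection{Jumps of lifts}

\begin{lem}\label{jump}
Let $\sigma_0=(Z_0,\cP)$ and $X\in\cC$. If $\Im Z_0$ is injective, $\ind_\sigma(X)$ is constant near $\sigma_0$. Suppose instead that $\Im Z_0$ has kernel $\Z\delta$, with $Z_0(\delta)>0$. Then $\ind_\sigma(X)$ has constant values $\ind_\pm(X)$ for $\sigma$ near $\sigma_0$ with $\pm\Im Z(\delta)>0$, and
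\[
\ind_-(X)=\ind_+(X)+u(X)\chi(\delta,-),\qquad u(X)\geq0.
\]
Putting $d_i=\ind_\pm(T_i)(\delta)$, we have $u(T_i)=-\mu d_i$ for some $\mu\in\Q$.
\end{lem}

\begin{proof}
Let $Y$ be the lift of $X$ for $\cP(-2,-1]$. For $|\theta|\leq1$ the lift for $\cP(\theta-1,\theta]$ is obtained by removing from $Y$ its finitely many Harder-Narasimhan factors of phase $\leq\theta-1$. So the lifts $K_+$ for $\cP[-1,0)$ and $K_-$ for $\cP(-1,0]$ fit in a triangle
\begin{equation}\label{triangle}
K_-\to K_+\to V,\qquad V\in\cP(-1),
\end{equation}
and $\Hom(K_-,\cP(\leq\eps-1))=0=\Hom(K_+,\cP(>1-\eps))$ for some $\eps>0$. If $\Im Z_0$ is injective then $V=0$, and the first claim follows. Otherwise define $u(X)$ by $\ul V=-u(X)\delta$. For nearby $\sigma$ the object $V$ is semistable of phase $-1+\eta$, where $\eta$ has the sign of $\Im Z(\delta)$. By \eqref{triangle} and \eqref{CY}, the lift for $\sigma$ is $K_+$ if $\eta>0$ and $K_-$ if $\eta<0$.

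Write $P_i^\pm$, $V_i$ for these objects when $X=T_i$. By Lemma \ref{lifts} the sum $\sum_{k\geq-m}(-1)^k\dim\Hom(P_i^\pm,P_j^\pm[k])$ is the same for both signs. For $m\gg0$, \eqref{triangle} and \eqref{CY} show that the two sums differ by $u(T_j)d_i-u(T_i)d_j$. So this number is zero. Finally $(d_i)\neq0$, because the $\ind_\pm(T_i)$ form a basis.
\end{proof}

\section{Upper cluster algebras and semistable modules}\label{sec:upper}

\subsection{Generic characters}
Fix coefficients of full rank. This means a lattice $\sM=N^\vee\oplus\sM'$ and an injective map $\bb\colon N\to\sM$ with first component $d\mapsto\chi(d,-)$. We write $x^{\bg}$ for the monomial of $\bg\in\sM$, $g$ for the first component of $\bg$, and $y^d=x^{\bb(d)}$. Let $\cU\subset\C[\sM]$ be the upper cluster algebra, with initial cluster $a_i=x^{[P_i]}$, exchange polynomials $1+y_j$ up to monomials, and invertible frozen variables.

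A \emph{general} two-term object of class $g$ is given by a point of a dense Zariski open subset of $\Hom(P^0,P^1)$, where $P^0$ and $P^1$ have no common summand and $[P^0]-[P^1]=g$. For such an object $Y$ the \emph{generic character} is
\[
G_{\bg}=x^{\bg}\sum_d\chi_{\rm top}\big(\operatorname{Quot}_d H^1(Y)\big)y^d.
\]
We use the following results of Plamondon \cite{Pl} and Qin \cite[Theorem 1.2.3 and Section 3]{Qi}. The $G_{\bg}$ form a basis of $\cU$. The cluster variables are the characters of the summands of the iterated mutations of $T$. The exponents $\bg+\bb(\ul{H^1(Y)})$ of the last terms of the $G_{\bg}$, their codegrees, are pairwise distinct.

A \emph{weight} is an element $\ell\in\sM_\R^\vee$, and we always put $h=-\ell\circ\bb$. The \emph{$\ell$-face} of $f\in\C[\sM]$ is the face of its Newton polytope on which $\ell$ is maximal. If $\ell$ is \emph{irrational}, that is injective on $\sM$, this face is a point, the \emph{leading exponent} of $f$. The $\ell$-face of $G_{\bg}$ contains $\bg+\bb(\ul U)$ when $U$ is the largest or the smallest quotient minimising $h$, since each is the only quotient of its class.

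\begin{theorem}\label{approx}
Let $0\neq f\in\cU$, let $\ell_0$ be any weight and let $\eta>0$. There are $\bg\in\sM$ and $m\geq1$ such that the $\ell_0$-face of $G_{\bg}$, divided by $m$, lies in the $\eta$-neighbourhood of the $\ell_0$-face of $f$.
\end{theorem}

This is an asymptotic analogue, for generic characters, of the valuative independence of theta functions \cite{CMMM}. The proof occupies Sections \ref{ext}--\ref{count}. We first record a consequence.

\begin{corollary}\label{nonneg}
Suppose that the $\ell$-face of $f\in\cU$ is a single point, with first component $k$. Then $k(E)\geq0$ for every $h$-semistable module $E$.
\end{corollary}

\begin{proof}
Take $\bg$, $m$ as in the Theorem and $K$, $U$ as in Lemma \ref{tilt}. Let $V\subset U$ be the largest $h$-semistable submodule. Both $U$ and $U/V$ give points of the $\ell$-face of $G_{\bg}$. So $\dim V=O(\eta m)$ and $[K]=mk+O(\eta m)$. Now
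\[
[K](E)\geq-\dim\Ext^1(K,E)=-\dim\Hom(E,V)\geq-\dim E\dim V.
\]
Divide by $m$ and let $\eta\to0$.
\end{proof}

\subsection{Extensions}\label{ext}
Here and in Section \ref{sat} we fix $h$ injective on $N$, write $U=U_h$, and take lifts for $A_h$.

\begin{lem}\label{extensions}
Let $Y'$, $Y''$ be two-term objects with lifts $K'$, $K''$. Suppose that every extension $Y$ of either one by the other has $\ul{U(Y)}=\ul{U(Y')}+\ul{U(Y'')}$. Then every extension of $K'$ by $K''$ is the lift of an extension of $Y'$ by $Y''$.
\end{lem}

\begin{proof}
Given $Y''\to Y\to Y'$, the image of $H^1(Y'')$ in $U(Y)$ is a quotient of $H^1(Y'')$, and its cokernel is a quotient of $H^1(Y')$. By hypothesis both minimise $h$. So $0\to U(Y'')\to U(Y)\to U(Y')\to0$ is exact. Taking cocones we get a triangle of lifts, isomorphic to the given triangle in $\cC$. Hence $\Ext^1(Y',Y'')\subset\Ext^1(K',K'')$ as subspaces of $\Ext^1_\cC(Y',Y'')$, and likewise in the other order. The spaces $\Ext^1(K',K'')$ and $\Ext^1(K'',K')$ are orthogonal for the Calabi-Yau pairing of $\cC$, because $\Ext^2(K',K')=0$. By \eqref{half} both inclusions are equalities.
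\end{proof}

\subsection{Saturation}\label{sat}
Let $Y_g$ denote a general two-term object of class $g$. The divisibility argument in the next proof is the one used for ranks of matrix spaces in \cite{IQS}.

\begin{lem}\label{saturation}
For each $g$ there is $w(g)\in N$ such that $\ul{U(Y_{mg})}=m\,w(g)$ for all sufficiently divisible $m$.
\end{lem}

\begin{proof}
Having a quotient of a given class is a closed condition, so $h(U(Y))$ is largest for general $Y$. Comparing with direct sums, $h(U(Y_{mg}))/m$ does not decrease when $m$ is replaced by a multiple. The vectors $\ul{U(Y_{mg})}/m$ are bounded, so it suffices to show that they are integral.

The objects of class $mg$ are parametrised by tuples of $m\times m$ matrices, to which we may add two unused matrices. On a dense open set invariant under conjugation, the component of $U$ at a vertex is a $GL_m$-equivariant vector bundle $\cE$ on which scalars act with weight one. The rational equivariant sections of $\Hom(\C^m,\cE)$ form a space of dimension $m\operatorname{rk}\cE$ over the field of invariants. This space is a module over the division algebra of generic matrices, which has dimension $m^2$. So $m$ divides $\operatorname{rk}\cE$.
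\end{proof}

\begin{lem}\label{injective}
The map $g\mapsto g+\chi(w(g),-)$ is injective.
\end{lem}

\begin{proof}
We adapt Schofield's computation of generic extension groups \cite{Sc}; see also \cite{Fe}. Suppose that $g$ and $g'$ have the same image $k$. After passing to a common multiple, Lemma \ref{saturation} holds for both of them and all $m\geq1$. Let $K$, $K'$ be the lifts of $Y_g$, $Y_{g'}$. An iterated extension of $m$ copies of $Y_g$ degenerates to $Y_g^{\oplus m}$, so by semicontinuity it has $\ul U=m\,w(g)$. By Lemma \ref{extensions} the lifts of these objects form a class $\cK$ closed under extensions.

Fix a vertex $i$ and let $E_0\in\cF_h$ be the torsion-free quotient of $H^0(P_i)$. By Lemma \ref{tilt}, $\dim\Ext^1(-,E_0)$ is the $i$-th component of $\ul U$. It is therefore additive on $\cK$, which means that the composition maps
\begin{equation}\label{petri}
\Hom(K_1,E_0)\otimes\Ext^1(K,K_1)\to\Ext^1(K,E_0)\qquad(K_1\in\cK)
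\end{equation}
are zero.

As long as there is a nonzero map $K\to E_j$, let $E_{j+1}$ be the quotient of $E_j$ in $A_h$ by its image $B_j$. Each $E_j$ lies in $\cF_h$, and
\[
0\to H^0(B_j)\to E_j\to E_{j+1}\to H^1(B_j)\to0
\]
is an exact sequence of modules. Here $H^1(B_j)$ is a quotient of the fixed module $H^1(K)\in\cT_h$. So $h(E_j)\leq0$ never decreases, and it increases by a definite amount when $H^1(B_j)\neq0$. In the other case $\dim E_j$ drops. Hence the process stops, at an object $E$ with $\Hom(K,E)=0$.

The kernel $C_j$ of $E_0\to E_j$ is the image of a map $K_j\to E_0$ with $K_j\in\cK$. This follows by induction: by Lemma \ref{lifts}(i) the composite $K\to E_j\to C_j[1]$ lifts to $K_j[1]$, and the resulting extension $K_{j+1}$ maps onto $C_{j+1}$. By Lemma \ref{lifts}(i) and \eqref{petri}, the map $\Ext^1(K,C_j)\to\Ext^1(K,E_0)$ is zero. Therefore
\[
w(g)_i=\dim\Ext^1(K,E)=-k(E)\leq\dim\Ext^1(K',E)\leq\dim\Ext^1(K',E_0)=w(g')_i.
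\]
By symmetry $w(g)=w(g')$, and so $g=g'$.
\end{proof}

\subsection{Proof of Theorem \ref{approx}}\label{count}
For irrational $\ell$ put $\kappa_\ell(\bg)=\bg+\bb(w(g))$. This is an injective map $\sM\to\sM$, and $l\kappa_\ell(\bg)$ is the leading exponent of $G_{l\bg}$ for sufficiently divisible $l$.

Let $\Pi\subset\sM_\R$ be a polytope cut out by irrational weights, with $\Newt(f)$ in its interior. Let $\cU_m$ be the space of elements of $\cU$ with Newton polytope in $m\Pi$. Let $\Delta_m$ be the set of $\bg$ with $G_{l\bg}\in\cU_{lm}$ for all sufficiently divisible $l$. Write $r=\operatorname{rk}\sM$ and consider the property
\begin{equation}\label{star}
\dim\cU_m\leq\#\Delta_m+o(m^r).
\end{equation}
It holds for a polytope $\Pi_0$ cut out by weights which are negative on all $\bb(e_j)$ or positive on all $\bb(e_j)$. Indeed for such weights the $G_{\bg}$ have distinct leading exponents. So $\cU_m$ is spanned by the $G_{\bg}$ which it contains, and their labels lie in $\Delta_m$ by semicontinuity.

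Assume \eqref{star} for $\Pi$ and let $\ell$ be irrational. The set $\Lambda_m$ of leading exponents of nonzero elements of $\cU_m$ has $\dim\cU_m$ elements. These sets form a graded semigroup. It generates $\sM\oplus\Z$, because $f\in\cU_1$ and, for large $m$, the product of $f^m$ with any initial or frozen variable lies in $\cU_m$. Let $O$ be the closed convex hull of $\bigcup\Lambda_m/m$. It has nonempty interior, and by the theorem of Okounkov and Khovanskii \cite[Proposition 2.1]{LM},
\[
\#\Lambda_m=\operatorname{vol}(O)m^r+o(m^r).
\]
Now $\kappa_\ell$ embeds $\Delta_m$ in $mO\cap\sM$. By \eqref{star}, both $\Lambda_m$ and $\kappa_\ell(\Delta_m)$ contain all but $o(m^r)$ points of $mO\cap\sM$. Counting the points with $\ell\leq ms$, we see that \eqref{star} also holds for $\Pi\cap\{\ell\leq s\}$.

Starting from $\Pi_0$ we obtain \eqref{star} for polytopes $\Pi$ arbitrarily close to $\Newt(f)$. Choose an irrational $\ell$ so close to $\ell_0$ that the leading exponent $\bk\in O$ of $f$ lies in its $\ell_0$-face. By the previous paragraph there are $m$ and $\bg\in\Delta_m$ with $\kappa_\ell(\bg)/m$ arbitrarily close to $\bk$. Then $\Newt(G_{l\bg})/lm$ lies in $\Pi$ and contains a point close to $\bk$. So its $\ell_0$-face lies close to that of $f$.\qed

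\subsection{Objects which do not jump}
Return to the wall of Lemma \ref{jump}, and put $d=(d_i)\in N$. Let $\Phi_\pm$ be given by Lemma \ref{auto} on its two sides. Then $\Phi_\pm(d)=\delta$ and
\begin{equation}\label{shear}
\Phi_-(k)=\Phi_+(k)-\mu\,k(d)\,\chi(\delta,-)\qquad(k\in N^\vee).
\end{equation}
Dually, $\Phi_+$ and $\Phi_-$ agree on $N$ modulo $\delta$. So $h_0=\Im Z_0\circ\Phi_\pm$ does not depend on the sign. Let $\ell_0$ be a weight inducing $h_0$ whose kernel on $\sM_\Q$ is spanned by $\bb(d)$. The $\ell_0$-face of $f$ is then a segment, and we write $\len(f)\bb(d)$, with $\len(f)\geq0$, for the difference of its endpoints. If $X$ is general of class $g$, then \eqref{index} and \eqref{shear} give
\begin{equation}\label{catjump}
u(X)\,\chi(\delta,-)=\big(\len(G_{\bg})-\mu\ind_\pm(X)(\delta)\big)\,\chi(\delta,-).
\end{equation}

\begin{lem}\label{nojump}
If some general $X$ has $\ind_\pm(X)(\delta)>0$, then there is a general $X$ with $\ind_\pm(X)(\delta)>0$ and $u(X)=0$.
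\end{lem}

\begin{proof}
Applying $\Phi_+^{-1}$, we may assume that $\bG$ is the lift of $T$ for $A=\cP[-1,0)$. A stable object $E$ of phase $-1$ is simple in $A$, and $\ul E$ is a negative multiple of $\delta$. If $u(X)\neq0$, the lift $K=K_+$ has a nonzero map to such an $E$, and the induced map $\Ext^1(K,K)\to\Ext^1(K,E)$ is onto. If it is also zero, then $[K](E)>0$, so $\ind_\pm(X)(\delta)<0$.

This applies to the rigid objects $T_i$. So if some $d_i>0$ we can take $X=T_i$. Otherwise $\chi(\bG,E)>0$ for every stable $E$ of phase $-1$. Then $E$ is a quotient of $\bigoplus V_i$, so there are finitely many such $E$. Also $\Ext^1(\bG,E)=0$ by the surjection above, so $E$ is a module. It lies in $\cF_h$ for $h=\Im Z$ injective and close to $h_0$ on the positive side.

Take $Y$ general of the given class, such that $U_h$ forms a vector bundle near $Y$ and each $\dim\Hom(E,U_h)$ is locally constant. A self-extension of $Y$ is a first order deformation. Its quotient $U_h$ is the restriction of this bundle to the deformation, since that has the least possible value of $h$. By Lemmas \ref{extensions} and \ref{tilt}, every self-extension $K_2$ of $K$ has $\dim\Ext^1(K_2,E)=2\dim\Ext^1(K,E)$. So the maps $\Ext^1(K,K)\to\Ext^1(K,E)$ vanish, and $u(X)=0$.
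\end{proof}

\section{Decorated local systems}\label{sec:loc}

From now on $Q$ is the Fock-Goncharov quiver. It is connected since $n\geq3$. By Goncharov and Shen \cite[Theorems 1.2 and 1.3]{GS} it has a reddening sequence, and changing the framing at a puncture acts on the moduli space of framed $PGL_n$-local systems by a cluster transformation.

\subsection{The cluster structure}
Let $S$ be the complement of small open discs around the punctures, with a base point on each boundary circle. Let $\cM$ be the moduli stack of $SL_n$-local systems on $S$ with a flat flag $F^\bullet$ along each boundary circle, and with a generator of each line $\det F^k$, $0<k<n$, at each base point. We call the generators \emph{decorations}. They are not required to be invariant under monodromy, and their monodromies are $(n-1)p$ invertible functions $t$. A function is \emph{homogeneous} if it is an eigenvector for rescaling the decorations.

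We recall the coordinates of \cite{FG}. A vertex $i\in I$ is a triple $(n_1,n_2,n_3)$ of nonnegative integers with sum $n$, at most one of them zero, attached to the corners of a triangle. Triples on a common edge are identified. Transport the decorations to each corner along a fixed boundary path, and let $a_i$ be the wedge product of the generators of $\det F_1^{n_1}$, $\det F_2^{n_2}$ and $\det F_3^{n_3}$. The coordinates $y_j$ are the triple ratios and cross-ratios of the flags. They are birational coordinates on the space of framed $PGL_n$-local systems, and $y_j=\pm\prod_ia_i^{\chi(e_j,e_i)}$ up to a monomial in the $t$. After rescaling the $a_i$ and $t$ by constants to remove the signs, we obtain coefficients $(\sM,\bb)$ of full rank as in Section \ref{sec:upper}, with frozen variables $t$.

\begin{lem}\label{functions}
The stack $\cM$ is irreducible, and its ring of regular functions is $\cU$.
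\end{lem}

\begin{proof}
For a triangle or a quadrilateral, the configurations of decorated flags which are transverse along the sides form a smooth affine variety, whose coordinate ring is the upper cluster algebra \cite{BFZ}, \cite[Theorem 4.3]{IOS}. So the initial and adjacent cluster tori cover it up to codimension two. A transverse pair of decorated flags has no automorphisms and is classified by the functions $a_i$ of its edge. Gluing polygons, we find that the initial and adjacent tori of $\cU$ are open in $\cM$. Up to codimension two, they cover the locus where at most one edge of the triangulation has non-transverse flags.

Stratify $\cM$ by the relative position of the flags along each edge $e$, and let $c_e$ be the codimension of this position among all pairs. The codimension of a stratum is $\sum_\triangle c_\triangle-\sum_ec_e$, where $c_\triangle$ is the codimension of the triples of flags with the three prescribed positions. If the sides of a triangle have $c_1\geq c_2\geq c_3$, then $c_\triangle\geq c_1+c_2$, so it contributes at least $(c_1+c_2-c_3)/2$. If $c_1=c_2=c_3=1$ then $c_\triangle\geq3$. Indeed the first two flags have no common proper subspace, as $n\geq3$, so the third lies on two distinct Schubert divisors. Thus a triangle contributes at least $1/2$ if it has a non-transverse side, and at least $1$ if it has two. Each edge borders two distinct triangles. So strata with a non-transverse edge have positive codimension, and those with two such edges have codimension at least two.

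The usual presentation of $\pi_1(S)$ now shows that $\cM$ is an irreducible local complete intersection, smooth in codimension one, and hence normal. So its regular functions are those on the union of the initial and adjacent tori. These form $\cU$ by \cite[Corollary 1.9]{BFZ}.
\end{proof}

\subsection{The bracket}
A \emph{network} is a function on $\cM$ obtained by contracting, with invariant tensors, the parallel transports along finitely many arcs and the decorations transported along finitely many boundary paths. The $a_i$ are networks. Where a network $f$ is nonzero, the variation of $\log f$ under a change $\dot\nabla$ of the connection is $\sum\int\operatorname{tr}(\xi\dot\nabla)$, for flat traceless endomorphisms $\xi$ along the arcs and paths. By gauge invariance they form a cycle ending at the base points, and $\xi$ preserves the flag along the boundary paths.

The cotangent space of $\cM$ is the homology group of such cycles, where we also allow ends elsewhere on $\partial S$ with coefficients in the nilradical of the flag. Move the base points of a second cycle slightly along $\partial S$ and intersect using the trace form. This gives a bilinear form on the cotangent space, a version of Goldman's bracket. We write $\{f,f'\}$ for its value on $d\log f$ and $d\log f'$. It is the derivative of $\log f'$ when the local system is cut along the first cycle and reglued by $e^{s\xi}$. If $f'$ does not depend on the decorations, then $\{f,f'\}=-\{f',f\}$ and $\{t,f'\}=0$.

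\begin{lem}\label{bracket}
The brackets $\{a_i,a_j\}$ are constant, and $\{a_i,y_j\}=\eps\delta_{ij}$ for a sign $\eps$ which depends only on orientation conventions.
\end{lem}

\begin{proof}
The deformations involved are the eruption and shearing flows of \cite{SWZ}. Let $i=(n_1,n_2,n_3)$, and let $\xi_1,\xi_2,\xi_3$ be the projectors of the decomposition $F_1^{n_1}\oplus F_2^{n_2}\oplus F_3^{n_3}$. Modulo scalars, the cycle of $a_i$ is the tripod with $\xi_k$ on its $k$-th leg. We compute in the universal cover, one lift of the tripod at a time. Up to rescaling decorations by constant powers of $e^s$, all other triangles move rigidly, and the given triple becomes $(F_1,F_2,e^{s\xi_2}F_3)$. There are two equivalent descriptions obtained by cyclic symmetry.

Let $j=(n_1',n_2',n_3')$ lie in this triangle. By symmetry assume $n_2'\geq n_2$, with strict inequality if $j\neq i$. Since $e^{s\xi_2}$ acts trivially modulo $F_2^{n_2}$, the function $a_j$ changes only by the rescaling. This proves the first claim. A triple ratio $y_j$ is computed modulo $\sum_kF_k^{n_k'-1}$, so it does not change unless $j=i$. A cross-ratio on the edge $12$ involves $F_3$ only through the line $F_3^1$, which is fixed if $n_3>0$. If $n_3=0$ the same quotient argument applies. The other edges are symmetric. Finally $y_i$ is multiplied by $e^{\pm s}$, by a computation in dimension three or two. So $\{a_i,y_j\}=\eps_i\delta_{ij}$. Since $\{y_j,y_k\}=\chi(e_j,e_k)\eps_k$ is skew and $Q$ is connected, the $\eps_i$ are equal.
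\end{proof}

Reversing all arrows inverts the $y_j$, and the reversed quiver is the quiver of a mirror image of the triangulation. As the triangulation is arbitrary, we may assume $\eps=1$ for the sign of intersection numbers fixed below.

\section{The $R\to\infty$ limit}\label{sec:limit}

In this Section we compute the growth of regular functions along $\nabla_R$. The main step is the construction of many networks whose growth can be read off from local WKB estimates.

\subsection{General setup}\label{setup}
Let $\cE=\bigoplus_{j=0}^{n-1}K_C(D)^{-j}$ and let $\varphi$ be the companion Higgs field of $b$. Choose a logarithmic connection $\nabla_0$ on $\cE$, holomorphically over Teichm\"uller space, and put
\[
\nabla_R=\nabla_0-iR\varphi.
\]
After a rank one twist independent of $R$, this is an $SL_n$-local system. On the local sheets of $\Sigma$ put $\rho_j=-\Im\lambda_j$. A \emph{dominant arc} is a $C^1$ arc in $S$, avoiding the branch points and meeting $\partial S$ at most at its ends, together with a nonempty proper set $J$ of sheets over it, such that $\rho_j>\rho_{j'}$ on its tangent vectors for all $j\in J$, $j'\notin J$.

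We work near a point of $\cB$ in a \emph{chamber}, meaning that the residues $m_j$ over each puncture have distinct imaginary parts. Choose the discs small and number the sheets over them so that $\rho_1>\dots>\rho_n$ in the radial direction pointing away from the puncture. We use two standard WKB estimates, locally uniform in $b$. Both follow from the contraction of a neighbourhood of the dominant eigenspace in the Grassmannian; compare \cite{KNPS}.
\begin{enumerate}[(W1)]
\item Parallel transport in $\bigwedge^{|J|}\cE$ along a dominant arc is $\exp(iR\int\sum_J\lambda_j)$ times $\epsilon_J\otimes\epsilon_J^*+o(1)$. Here $\epsilon_J$ and $\epsilon_J^*$ are nonzero eigenvectors of $\varphi$ at the two ends, independent of $R$.
\item On each punctured disc there is a flat flag $F^\bullet$, with $F^k$ at distance $O(1/R)$ from the sum of the first $k$ eigenlines. Transport in $\det F^k$ along a boundary path has modulus $\exp(R\int\sum_{j\leq k}\rho_j+O(1))$.
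\end{enumerate}
Choose decorations of size $e^{Rs_k}$ for $s\in\R^{(n-1)p}$. This gives points of $\cM$ which depend holomorphically on $b$.

Let $\Lambda$ be the first homology of $\pi^{-1}(S)$ relative to the fibres over the base points, modulo pullbacks from $S$ and torsion. Its closed classes span $\Gamma_\Q$. By Riemann-Hurwitz $\operatorname{rk}\Gamma=(n^2-1)(2\mathsf g-2+p)=|I|$, so $\operatorname{rk}\Lambda=\dim\cM$. Define $\ell_{b,s}\in\Lambda_\R^\vee$ as the integral of $\rho$, plus $s_k$ for each path which starts at a base point on the first $k$ sheets. Shrinking the discs only shifts $s$. The map $(b,s)\mapsto(\ell_{b,s},\Im m)$ is a submersion. Indeed variations of the $q_k$ are the trace-free logarithmic differentials on the spectral curve, and one with real periods and real residues is zero; the dimensions agree.

We write $c\cdot c'$ for the intersection number of the trace-free parts of $c,c'\in\Lambda$, with the base points of $c'$ moved as before. For $\gamma\in\Gamma_\R$ let $\omega_\gamma$ be a trace-free closed form, vanishing near the boundary, such that $\int\omega_\gamma\wedge\beta=\oint_\gamma\beta$ for closed $\beta$. We fix signs by $c\cdot\gamma=\int_c\omega_\gamma$.

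\subsection{Dominant cycles}
An \emph{elementary chain} is either a dominant arc, lifted to its sheets $J$, or a possibly constant path in $\partial S$ from a base point, lifted to the first $k$ sheets. Let $\partial'$ denote the boundary modulo full fibres of $\pi$, with the initial point omitted in the second case. A \emph{dominant cycle} is a finite sum of elementary chains with $\partial'=0$. It has a class in $\Lambda$.

\begin{theorem}\label{cycles}
\begin{enumerate}[(i)]
\item If $0\neq\gamma\in\Gamma_\R$ and $c\cdot\gamma\geq0$ for all dominant cycles $c$, then $\Re Z_b(\gamma)>0$.
\item Dominant cycles generate the group $\Lambda$.
\end{enumerate}
\end{theorem}

By compactness, (i) gives finitely many dominant cycles $c_j$ such that $\Re Z_b$ is interior to the cone spanned by the functionals $c_j\cdot(-)$.

We argue by duality, in the manner of \cite{Su}. Let $\omega$ be a trace-free closed form vanishing near the boundary. A trace-free real function $\psi$ on $\pi^{-1}(S)$, defined away from the fibres over branch points, is \emph{monotone} for $\omega$ if
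\begin{equation}\label{mono}
\int_e\omega+\psi(\partial'e)\geq0
\end{equation}
for all elementary chains $e$. In particular $\sum_{j\leq k}\psi_j\geq0$ near the boundary.

\begin{lem}\label{bound}
There are a finite set $\Xi$ of interior points and a constant $C$ such that, for each point $z$, the bound $|\psi(z)|\leq C(\max_\Xi|\psi|+\sup|\omega|)$ follows from finitely many of the inequalities \eqref{mono}.
\end{lem}

\begin{proof}
By compactness it suffices to work near a point $x_0\in S$. Group the sheets into blocks according to the points of $\pi^{-1}(x_0)$. All but finitely many directions $\tau$ at $x_0$ strictly order the blocks by the value of $\rho(\tau)$. For $x$ near an interior point $x_0$, nearly straight arcs from $x_0-\eps\tau$ to $x$ and from $x$ to $x_0+\eps\tau$ are dominant for every union of leading blocks. This bounds the sum of $\psi$ over each block in terms of values over two fixed points. Near $\partial S$ we take $\tau$ radial and use $\sum_{j\leq k}\psi_j\geq0$ as the lower bound. This settles the case where $x_0$ is not a branch point.

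Consider a block of $k\geq2$ sheets, and a coordinate $x$ centred at $x_0$. Since $\Sigma$ is smooth, $\lambda=(\alpha_0+\alpha_1x^{1/k}+\cdots)dx$ with $\alpha_1\neq0$. So on a small disc the sheets of the block keep a fixed strict order along any curve whose direction in the coordinate $x^{(k+1)/k}$ is close to a fixed general one. Each point of the punctured disc lies on a straight line in this coordinate which misses $x_0$ and has one of two fixed general directions. In the coordinate $x$ this line is a convex curve turning by less than $\pi$. Replace it by a polygon through the given point, with a bounded number of sides, whose directions are close to those of the curve and bounded away from the directions which fail to order the blocks. Along each side, the first $j$ sheets of our block together with some whole blocks form a dominant set. The block sums are already bounded. So the sum of $\psi$ over these $j$ sheets is bounded by its values at the two ends of the polygon, up to a bounded error. The ends lie on the boundary of the disc, where $\psi$ is bounded.
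\end{proof}

\begin{lem}\label{positivity}
If a bounded function $\psi$ is monotone for $\omega$, then $\int\omega\wedge\Re\lambda\geq0$. In case of equality $\omega$ is exact relative to the boundary. If $\omega=0$ then $\psi$ vanishes at all interior points.
\end{lem}

\begin{proof}
Put $\beta=\omega+d\psi$. If a constant direction $\tau$ strictly orders the sheets on an open set, the partial sums $\sum_{j\leq k}\beta_j(\tau)$ in this order are nonnegative distributions. So $\beta$ is a measure. Summation by parts gives $\sum_j\beta_j(\tau)\rho_j(\tau)\geq0$, with equality only if $\beta(\tau)=0$. Averaging over $\tau$ and using $*\rho=\Re\lambda$, we find that $\pi_*(\beta\wedge\Re\lambda)$ is a nonnegative measure, which is zero only if $\beta=0$.

Let $\vartheta$ be a cutoff function which increases radially from $0$ to $1$ in a thin collar of $\partial S$. Then
\[
\int\omega\wedge\Re\lambda=\int\vartheta\,\beta\wedge\Re\lambda+\int\psi\,d\vartheta\wedge\Re\lambda.
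\]
The branch points do not contribute because $\psi$ is bounded. The last integrand is a nonnegative multiple of $\sum_j\psi_j\rho_j(\tau)$ with $\tau$ radial, so it is nonnegative too. If equality holds, then $\beta=0$ and $\psi=0$ almost everywhere near the boundary. If also $\omega=0$, then $\psi=0$ almost everywhere, and so at every interior point by monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cycles}]
Suppose that (i) fails for $\gamma$, and put $\omega=\omega_\gamma$. By Farkas' lemma, for each finite set $\cS$ of elementary chains there is a function $\psi_\cS$ satisfying \eqref{mono} for $e\in\cS$. Divide $(\psi_\cS,\omega)$ by $\max_\Xi|\psi_\cS|+\sup|\omega|$ and take a pointwise limit along an ultrafilter as $\cS$ increases. By Lemma \ref{bound} we get a bounded $\psi$, monotone for $\eta\omega$, with $\eta\geq0$ and $\max_\Xi|\psi|+\eta\sup|\omega|=1$. Since $\int\omega\wedge\Re\lambda=\Re Z_b(\gamma)\leq0$, Lemma \ref{positivity} gives $\eta=0$ and $\psi|_\Xi=0$. This is a contradiction.

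Suppose that an elementary chain $e$ occurs in no dominant cycle. Farkas' lemma gives functions $\psi_\cS$ for $\omega=0$ with $\psi_\cS(\partial'e)>0$. By Lemma \ref{bound} they are nonzero on $\Xi$ for large $\cS$, and we reach the same contradiction. Finally, a short general arc on one sheet is a difference of elementary chains modulo full fibres. So every class in $\Lambda$ is represented by a difference $e'-e''$ of sums of elementary chains with $\partial'e'=\partial'e''$. Complete $e''$ to a dominant cycle and add the same chains to $e'$. This proves (ii).
\end{proof}

\subsection{Networks from dominant cycles}

\begin{proposition}\label{networks}
Let $c$ be a dominant cycle. For every large integer $l$ there is a homogeneous network $f$ with
\[
\log|f(\nabla_R)|=R\,\ell_{b,s}(lc)+O(1),
\]
locally uniformly in $(b,s)$. For two such networks, $\{f,f'\}\to lc\cdot l'c'$ as $R\to\infty$.
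\end{proposition}

\begin{proof}
At each endpoint take the tensor product $\epsilon$ of the vectors $\epsilon_J$ of the incoming chains and the covectors $\epsilon_J^*$ of the outgoing arcs. Since $\partial'c=0$, it has weight zero for the maximal torus of $SL_n$ defined by $\varphi$. So its orbit is closed, by the Kempf-Ness theorem. The stabiliser of the line $\C\epsilon$ is generated by this torus and unipotent elements, so it fixes $\epsilon$. Thus distinct multiples of $\epsilon$ have distinct closed orbits. It follows that the degrees of the homogeneous invariant polynomials not vanishing at $\epsilon$ have no common factor, and so they include all large $l$. Contract the $l$-th tensor powers of the transports with these invariants. The estimate follows from (W1) and (W2).

By (W1), the coefficient $\xi$ of $d\log f$ at an interior point of a dominant arc tends to $l$ times the projector onto the sheets $J$, modulo scalars. Along a boundary path $\xi$ preserves the flag, and its diagonal part is $l$ times the projector onto the first $k$ sheets, modulo scalars. Put the two networks in general position and push their boundary paths into the discs. Each crossing then contributes in the limit the corresponding intersection number on $\Sigma$.
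\end{proof}

\subsection{Leading classes}

\begin{lem}\label{leading}
Let $f\in\cU$ be nonzero and homogeneous. Locally in a chamber, for $\ell_{b,s}$ outside finitely many rational hyperplanes,
\[
\log|f(\nabla_R)|=R\,\ell_{b,s}(c(f))+O(1)
\]
with $c(f)\in\Lambda_\Q$ locally constant and independent of $s$. Near a point where $\Im Z_b$ has kernel $\Z\delta$, the values $c_\pm(f)$ on the sides $\pm\Im Z(\delta)>0$ satisfy
\[
c_-(f)=c_+(f)+\nu(f)\delta,\qquad\nu(f)\geq0.
\]
\end{lem}

\begin{proof}
Choose networks $f_1,\dots,f_r$ as in Proposition \ref{networks} whose classes form a basis of $\Lambda_\Q$. Outside finitely many hyperplanes, a nonzero polynomial in them is dominated by one monomial. So they are algebraically independent, and $f$ satisfies an irreducible equation $\sum_jp_j(f_1,\dots,f_r)f^j=0$. Two of its terms have comparable size, which gives the estimate for some $c(f)$ in a finite set. Outside further hyperplanes $\ell_{b,s}$ separates this set, so $c(f)$ is locally constant by continuity. It is independent of $s$ by homogeneity.

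The functions $R^{-1}\log|f(\nabla_R)|$ are plurisubharmonic in $b$ and locally uniformly bounded above. So their limit is plurisubharmonic as a distribution. It is linear in $\ell_{b,s}$ on each side of the hyperplane, and $\ell_{b,s}$ is pluriharmonic. Hence it is continuous and convex across the hyperplane. Since $\ell_{b,s}(\delta)=-\Im Z_b(\delta)$, this is the last claim.
\end{proof}

We extend $c$ to quotients by $c(f/f')=c(f)-c(f')$, and put $\gamma_j=c(y_j)$.

\begin{proposition}\label{basis}
Let $b$ be generic. Then $c(a_i)\cdot\gamma_j=\delta_{ij}$ and $c(a_i)\cdot c(a_j)=\{a_i,a_j\}$. The map $L_b\colon e_j\mapsto\gamma_j$ is an isomorphism $N\to\Gamma_b$ taking $\chi$ to the intersection form. For general $s$ the weight $\ell=\ell_{b,s}\circ c$ on $\sM$ is irrational and has $h=\Im Z_b\circ L_b$. The leading exponent of a homogeneous $f\in\cU$ has first component $c(f)\cdot L_b(-)$.
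\end{proposition}

\begin{proof}
As a function of $(\log f_1,\dots,\log f_r)$, the root $a_i$ of its equation is holomorphic on a ball of radius proportional to $R$ around our point, since the discriminant and the leading coefficient are dominated by monomials there. The estimate of Lemma \ref{leading} holds on this ball. By Cauchy's estimate the coefficients of $d\log a_i$ in terms of the $d\log f_j$ converge to those of $c(a_i)$ in terms of the $c(f_j)$. The same holds for the $t$. The formulae for the intersection numbers now follow from Lemma \ref{bracket} and Proposition \ref{networks}.

By (W2) the classes $c(t)$ are boundary loops. They are independent and pair trivially with $\Gamma$. So $c\colon\sM\to\Lambda_\Q$ is injective, and $\gamma_j\cdot\gamma_k=\chi(e_j,e_k)$. Thus $\ell$ is irrational, $f$ is dominated by its leading monomial, and the last claim follows.

It remains to show that the $\gamma_j$ span $\Gamma$ over $\Z$. By Theorem \ref{cycles}(ii) and Proposition \ref{networks} for two consecutive values of $l$, every class in $\Lambda$ is $c(f)$ for a Laurent monomial $f$ in networks. So $\Lambda\subset c(\sM)$ and $\Lambda\cdot\gamma_j\subset\Z$. By Poincar\'e duality $\gamma_j\in\Gamma$. Conversely, if we start from a cycle in $\Gamma$, the function $f$ does not depend on the decorations and is invariant under twisting by $\mu_n$-local systems. So it is a rational function of the $y_j$, and $c(f)$ lies in the span of the $\gamma_j$.
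\end{proof}

\subsection{Walls}
Consider a point of a chamber where $\Im Z_b$ has kernel $\Z\delta$, and take $s$ general. Put $d_i=c_\pm(a_i)\cdot\delta$, so that $d=L^{-1}(\delta)$ on both sides. By Lemma \ref{leading} the weights $\ell$ on the two sides have a common limit $\ell_0$, with kernel spanned by $\bb(d)$. Since $c(a_i)\cdot c(a_j)$ does not jump, we have $\nu(a_i)d_j=\nu(a_j)d_i$. So $\nu(a_i)=-\mu'd_i$ for some $\mu'\in\Q$. The leading exponents of $f$ on the two sides are the ends of its $\ell_0$-face, which gives
\begin{equation}\label{geojump}
\nu(f)=\len(f)-\mu'\,c_\pm(f)\cdot\delta.
\end{equation}
This is the geometric counterpart of \eqref{catjump}.

\section{Stability conditions from spectral curves}\label{sec:proof}

We now prove Theorems \ref{main} and \ref{tropical}. A \emph{local family} over a connected open set in $\cB$ is a flat identification $\Gamma\cong N$ together with a continuous map $b\mapsto\sigma_b$ with central charge $Z_b$. We call it \emph{geometric} at a generic point $b$ if
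\begin{equation}\label{geometric}
\ind_{\sigma_b}(T_i')(\gamma_j)=\delta_{ij}
\end{equation}
for some iterated mutation $T'$ of $T$ whose quiver is identified with $Q$. By \cite{KY}, $T'$ comes from a presentation of the same categories by $Q$ and another nondegenerate potential. So all our results apply to $T'$, and we will write $T$ for it. Then \eqref{geometric} says that $\Phi$ acts on $N$ as $L_b$. In this case $\Phi^{-1}\sigma_b$ is the adapted stability condition with central charge $Z_b\circ L_b$, and $\chi$ is the intersection form.

\subsection{Local models}
The circle acts on $\cB$ by $q_k\mapsto e^{ik\theta}q_k$, multiplying $Z$ by $e^{i\theta}$.

\begin{proposition}\label{models}
Every $b\in\cB$ has a rotation $e^{i\theta}b$ with a neighbourhood $O$ in a chamber such that $L_{b'}$ is a constant $L$ for generic $b'\in O$, and $(\Im Z_{b'}\circ L,\Re Z_{b'}\circ L)$ is positive for all $b'\in O$ and all nondegenerate potentials. If $b$ is generic we can take $\theta=0$.
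\end{proposition}

\begin{proof}
The residues over each puncture are distinct, so after a rotation $b$ lies in a chamber. Choose finitely many dominant cycles $c_j$ whose cone has $\Re Z_b$ in its interior, with networks $f_j$. These properties persist on a neighbourhood of $b$, in which the $c(a_i)$ jump along finitely many walls $\Im Z(\delta)=0$. At a general point of such a wall $\mu'\neq0$ and $\nu(f_j)=0$. So \eqref{geojump} gives $\mu'c_j\cdot\delta\geq0$ for all $j$, and therefore $\Re Z_b(\delta)\neq0$. Hence a further small rotation moves $b$ off all these walls.

Near the new point the map $c\colon\sM\to\Lambda_\Q$ is constant, and the weights $\ell$ fill an open set. For all these weights the $\ell$-face of $f_j$ is the same single point. By Corollary \ref{nonneg} and Proposition \ref{basis}, $c_j\cdot L(\ul E)\geq0$ for every module $E$ which is semistable for some $h'$ near $\Im Z_{b'}\circ L$. Since $\Re Z_{b'}$ is interior to the cone of the $c_j$, the pair is positive.
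\end{proof}

\subsection{Wall-crossing}

\begin{proposition}\label{propagation}
A local family which is geometric at one generic point is geometric at all generic points.
\end{proposition}

\begin{proof}
Join two generic points by a path avoiding countably many subsets of real codimension two. We can arrange that each point $b$ of the path is of one of the three types below. It suffices to show that near such a point the property holds at all generic points or at none.

\emph{Type 1: $b$ is generic.} Both $\ind_\sigma(T_i)$ and $\gamma_j$ are locally constant, by Lemmas \ref{jump} and \ref{leading}. As for the next type, $T$ itself does not change.

\emph{Type 2: $b$ lies in a chamber, $\Im Z_b$ has kernel $\Z\delta$, and $Z_b(\delta)>0$.} Suppose that $\ind(T_i)=c(a_i)\cdot(-)$ on one side. Then the vector $d$ and the weight $\ell_0$ in \eqref{catjump} and \eqref{geojump} can be taken to be the same. The two functionals jump by $-\mu d_i\chi(\delta,-)$ and $-\mu'd_i\chi(\delta,-)$. If $\chi(\delta,-)=0$ there is nothing to prove. Otherwise we must show that $\mu=\mu'$.

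By Theorem \ref{cycles}(i) there is a dominant cycle with a network $f$ such that $c(f)\cdot\delta>0$. As $\nu(f)=0$, we have $\len(f)=\mu'c(f)\cdot\delta$. Theorem \ref{approx} gives general objects $X$, with characters $G$, and integers $m$ such that
\[
\len(G)/m\leq\len(f)+o(1),\qquad\ind_\pm(X)(\delta)/m=c(f)\cdot\delta+o(1).
\]
Since $u(X)\geq0$, formula \eqref{catjump} gives $\mu\leq\mu'$. On the other hand, Lemma \ref{nojump} provides a general $X$ with $\ind_\pm(X)(\delta)>0$ and $\len(G)=\mu\ind_\pm(X)(\delta)$. We have $\ind_\pm(X)(\delta)=c_\pm(G)\cdot\delta$ by \eqref{index} and Proposition \ref{basis}. Since $\nu(G)\geq0$, formula \eqref{geojump} gives $\mu'\leq\mu$.

\emph{Type 3: $\Im Z_b$ is injective, and exactly two residues over one puncture have the same imaginary part.} The real parts of the residues are distinct, so small boundary circles strictly order the sheets. By (W1) the boundary monodromies have eigenlines close to those of $\varphi$, depending holomorphically on the point of $\cB$ near $b$. The flags (W2) in the two adjacent chambers are two orderings of these eigenlines. So both framings are defined near $b$.

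Consider $a_i$ for the first framing. In the second chamber it is a rational function of the decorated local system with the second framing, so the proof of Lemma \ref{leading} applies there too. Thus in each chamber $R^{-1}\log|a_i|$ converges almost everywhere to a continuous, locally piecewise linear function of $\ell_{b,s}$ alone. The limit is plurisubharmonic near $b$, so it does not jump across the hypersurface separating the chambers. This hypersurface is transverse to the fibres of $\ell_{b,s}$. Hence the two functions of $\ell_{b,s}$ agree, and the classes $\gamma_j$ for the first framing are constant near $b$ on generic points of a fibre. By Lemma \ref{jump} and the previous cases, it remains to change the framing at a generic point of the second chamber where \eqref{geometric} holds for the first framing.

By \cite{GS} the coordinates $y_j'$ for the second framing are obtained by a sequence of mutations returning to $Q$. Let $a_i'$ and $T_i'$ be the corresponding cluster variables and objects. Each mutation preserves the relation $c(a_i)\cdot c(y_j)=\delta_{ij}$, as one checks by replacing each $1+y_k$ with its leading term. By \eqref{index} and Proposition \ref{basis} we have $\ind_\sigma(T_i')=c(a_i')\cdot(-)$. So \eqref{geometric} holds for $T'$ and the second framing.
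\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{tropical}}
Near a generic point, Propositions \ref{models} and \ref{criterion} give a local family of adapted stability conditions, with $\Gamma$ identified with $N$ by $L$. It is geometric. We claim that it continues along every path $b_\tau$, $\tau\in[0,1]$, in $\cB$.

Suppose that it has been continued for $\tau<1$, and choose $\theta$ and $O$ for $b_1$ as in Proposition \ref{models}. Using the action of $\C$ on $\Stab(\cD)$, continue the family from $b_\tau$ to $e^{i\theta}b_\tau$. For $\tau$ close to $1$ this point lies in $O$. By Proposition \ref{propagation} the continued family is geometric at a generic point of $O$. There it agrees, up to an autoequivalence, with the adapted stability condition with central charge $Z\circ L$. By Propositions \ref{models} and \ref{criterion} these adapted stability conditions form a continuous family over all of $O$. Lifts of a family of central charges are locally unique, so our family extends over $O$. Rotating back, it extends to $b_1$.

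By the monodromy theorem we obtain a map $\widetilde\cB\to\Stab(\cD)$. It is holomorphic because the periods are. It is geometric at every generic point, so $\chi$ is the intersection form. This proves Theorem \ref{main}. Theorem \ref{tropical} follows from Lemma \ref{leading}, Proposition \ref{basis} and \eqref{geometric}.\qed

\end{document}
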